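\documentclass[leqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Sp}{{\mathbb S}}
\newcommand{\dd}{{\rm d}}
\newcommand{\p}{\partial}
\newcommand{\om}{\omega}
\newcommand{\vt}{\vartheta}
\newcommand{\hV}{\widehat V}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\bG}{{\bf G}}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Loss of stability for the Lenard-Balescu equation]
{On global existence for the spatially homogeneous Lenard-Balescu equation: loss of stability in finite time}
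\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Lenard-Balescu equation presupposes that the velocity distribution is linearly Vlasov stable, and it has been an open question whether its own dynamics preserves this property. We show that it does not. For every repulsive potential in the class where local well-posedness is known, there are stable Schwartz data, uniformly as close as we wish to a given Maxwellian, whose smooth solution reaches a zero of the dielectric function in finite time. Nor do these data have a global symmetric $H$-solution with a regular dispersion function. The proof has two ingredients. Finite entropy dissipation, which we define through the {\it weak projection gradient} of He, Lu and Pulvirenti, forbids crossing the stability threshold. Estimates which are uniform up to the threshold show that the equation forces a crossing.
\end{abstract}
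\maketitle

\section{Introduction}

The Lenard-Balescu equation \cite{Ba,Le} describes the collisional relaxation of a homogeneous system with mean-field interaction. It refines the Landau equation by screening each collision with the dielectric function of the distribution itself. The derivation requires this function to have no zeros, which is the stability condition of Penrose \cite{Pe}. In physics the equation is regarded as valid until the distribution leaves the stable region \cite{CDR}, and other models are used for unstable plasmas \cite{BCH}. It is also known there that collisions can create positive slopes in a beam \cite{ES}. However, the Lenard-Balescu kernel grows as the threshold is approached, so it is not clear that the equation can ever carry a solution there.

The mathematical theory is perturbative or local in time. Strain \cite{St} studied the linearized Coulomb operator. For smooth potentials, Duerinckx and Winter \cite{DW} proved global well-posedness near a Maxwellian in weighted $H^2$, and local well-posedness for stable data. Jung and Nguyen \cite{JN} extended the first result to a periodic box, and Le Bihan \cite{LB} treated the quantum equation; see \cite{CGMT} for a recent account. Control of the dielectric function along the flow is singled out in \cite{Du,DW} as the obstacle to a global theory. For the Landau equation, in contrast, large data have global $H$-solutions \cite{Vi} and global smooth solutions \cite{GS}.

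In this work we answer the question of global existence for stable data in the negative.

\subsection{Setting of the problem}
We first write the equation, and then express it through Radon transforms.

\subsubsection{The equation}
For $v\in\R^3$ and $f_*=f(t,v_*)$, the equation is
\[
\p_tf=\nabla\cdot\int_{\R^3}B(v,v_*)\big(f_*\nabla f-f(\nabla f)_*\big)\dd v_*,\tag{LB}
\]
\[
B=\frac{\pi}{(2\pi)^3}\int_{\R^3}k\otimes k\,\frac{\hV(|k|)^2\,\delta(k\cdot(v-v_*))}{|\varepsilon(k,k\cdot v)|^2}\dd k,\qquad
\varepsilon(k,k\cdot v)=1+\hV(|k|)\int_{\R^3}\frac{k\cdot\nabla f(v_*)}{k\cdot(v-v_*)-{\rm i}0}\dd v_*.
\]

\noindent{\bf Assumptions on the potential.}
\begin{enumerate}
\item[({\bf A1})] $V$ is radial, $\hV\ge0$, $V\in L^1\cap\dot H^2(\R^3)$ and $xV\in L^2(\R^3)$.
\item[({\bf A2})] $V\ge0$ and $V\not\equiv0$.
\end{enumerate}
Condition (A1) is that of \cite{DW}. Gaussians and $e^{-|x|}$ satisfy both. From the formula $\hV(r)=\int V(x)\frac{\sin(r|x|)}{r|x|}\dd x$, the function $\hV$ is continuous, tends to $0$ at infinity and is $C^1$ on $(0,\infty)$. With $s(r)=1/\hV(r)\in(0,\infty]$ and $s_0=s(0)$ we also have
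\begin{equation}\label{V}
s(r)\ge s_0,\qquad 1-s_0/s(r)\ge c\min\{r^2,1\},\qquad \int_0^\infty r^3\hV(r)^2\dd r<\infty .
\end{equation}

\subsubsection{Basic properties}
For $\om\in\Sp^2$ and $u\in\R$, let $g=Rf(\om,u)$ be the integral of $f$ over the plane $\{\om\cdot v=u\}$, and let $g'=\p_ug$. The {\it dispersion function} is
\begin{equation}\label{Z}
Z[f](\om,u)=\int_\R\frac{g'(\om,u_*)}{u-u_*-{\rm i}0}\dd u_*=\int_0^\infty r\widehat f(-r\om)e^{-{\rm i}ru}\dd r,\qquad \Im Z=\pi g'.
\end{equation}
Thus $\varepsilon=1+\hV(|k|)Z(\om,\om\cdot v)$ with $\om=k/|k|$. We call $f$ {\it stable} if $Z[f]$ does not meet the half-line
\[
\Sigma=(-\infty,-s_0].
\]
This is Penrose's criterion. For a Schwartz function it is equivalent to $\inf|\varepsilon|>0$.

Let $\Sp^1(v-v_*)$ be the unit circle orthogonal to $v-v_*$. Integration in $|k|$ gives
\[
B=\frac1{|v-v_*|}\int_{\Sp^1(v-v_*)}\om\otimes\om\,A\big(Z(\om,\om\cdot v)\big)\dd\om,\qquad
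A(z)=\frac1{8\pi^2}\int_0^\infty\frac{r^3\,\dd r}{|s(r)+z|^2}\in(0,\infty].
\]
We abbreviate $A(Z)$ to $A$ and put $R^*S(v)=\int_{\Sp^2}S(\om,\om\cdot v)\dd\om$. Then (LB) becomes
\begin{equation}\label{FP}
\p_tf=\cL f:=\nabla\cdot(D\nabla f-bf),\qquad D=D[f]=R^*(\om\otimes\om\,Ag),\quad b=R^*(\om\,Ag').
\end{equation}

\subsection{Notations}\label{not}
We use the following conventions.

\noindent$\bullet$ $v=(y,v_3)$ with $y\in\R^2$, and $\rho=|y|$. A function is {\it axisymmetric} if it depends only on $(\rho,v_3)$. It is {\it symmetric} if it is also even in $v_3$.

\noindent$\bullet$ Planes with $\om\ne\pm e_3$ are parametrized by
\[
\om=\frac{(\cos\phi,\sin\phi,\vt)}{\sqrt{1+\vt^2}},\qquad u=\frac{x}{\sqrt{1+\vt^2}}.
\]
For axisymmetric $f$, $Z$ is a function of $(\vt,x)$. For symmetric $f$ it is even in $\vt$, and $Z(\vt,-x)=\overline{Z(\vt,x)}$.

\noindent$\bullet$ $\jb v=(1+|v|^2)^{1/2}$, and $L^p_k$, $W^{2,p}_k$, $H^s_k$ carry the weight $\jb v^k$. Throughout, $p=5/2$. The Littlewood-Paley projections $\Delta_j$, $j\ge0$, are inhomogeneous and have radial symbols.

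\noindent$\bullet$ $\|f\|_\cR=\sup_\om\|\jb u^8Rf(\om,\cdot)\|_{C^{3/2}(\R)}$. This norm controls $\sup_\om\|Z(\om,\cdot)\|_{C^{1/2}}$ and, for $f\ge0$, $\int\jb v^5f$. It also controls $\|f\|_{L^2}$, because
\begin{equation}\label{Pl}
\|\p_uRf\|^2_{L^2(\Sp^2\times\R)}=8\pi^2\|f\|_{L^2}^2 .
\end{equation}

\subsection{Main results, difficulties and strategies}

\subsubsection{$H$-solutions}
To ask whether a solution can pass the threshold, we use a formulation which assumes neither a bounded kernel nor the existence of $\nabla f$. He, Lu and Pulvirenti \cite{HLP}, following Villani \cite{Vi}, provide one for the Landau equation. They write the entropy dissipation in terms of a weak gradient in the directions $\om\in\Sp^1(v-v_*)$. The kernel $B$ gives a different weight to each of these directions, so their definition adapts directly.

\begin{definition}[\cite{HLP}]
Let $\Pi$ be the orthogonal projection onto $(v-v_*)^\perp$. A field $\bG\in L^1_{\rm loc}$ is the {\it weak projection gradient} of $F\in L^1_{\rm loc}(\R^3\times\R^3)$ if
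\[
\iint\Psi\cdot\bG\,\dd v\dd v_*=-\iint F\,(\nabla_v-\nabla_{v_*})\cdot(\Pi\Psi)\,\dd v\dd v_*
\]
for all $\Psi\in C^1_c$ vanishing on $\{v=v_*\}$. Such a field is orthogonal to $v-v_*$.
\end{definition}

If $\sqrt{ff_*}$ has the weak projection gradient $\bG$, we define the entropy dissipation by
\begin{equation}\label{Diss}
\cD(f)=2\iint\frac1{|v-v_*|}\int_{\Sp^1(v-v_*)}A\,(\om\cdot\bG)^2\,\dd\om\,\dd v\dd v_*\qquad(\infty\cdot0=0).
\end{equation}

\begin{definition}\label{Hsol}
A symmetric function $0\le f\in L^\infty([0,T];L^1\cap L^\infty)$ is a {\it regular symmetric $H$-solution} of (LB) if the following hold.

(i) $t\mapsto f(t)$ is continuous for $\|\cdot\|_\cR$, and $\nabla_{\vt,x}Z[f(t)]$ exists and is continuous in $(t,\vt,x)$.

(ii) $\sqrt{ff_*}$ has a weak projection gradient $\bG$ for a.e. $t$, and $\int_0^T\cD(f(t))\dd t<\infty$.

(iii) For $\varphi\in C_c^\infty(\R^3)$ and $t\le T$, whenever the right side converges absolutely,
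\[
\int\varphi\,(f(t)-f(0))\dd v=-\int_0^t\!\!\iint\frac{\sqrt{ff_*}}{|v-v_*|}\int_{\Sp^1(v-v_*)}A\;\om\cdot\big(\nabla\varphi-(\nabla\varphi)_*\big)\;\om\cdot\bG\;\dd\om\,\dd v\dd v_*\dd t' .
\]
\end{definition}

Stability is not part of the definition. Our first result is the following.

\begin{theorem}[Non-existence of global $H$-solutions]\label{T1}
Assume {\rm(A1)} and {\rm(A2)}. Let $\mu$ be a centred Maxwellian and let $0<\delta_0<1$. There is a stable symmetric Schwartz function $f_0$ with
\[
|f_0-\mu|\le\delta_0\mu\quad\hbox{on }\R^3
\]
such that {\rm(LB)} has no regular symmetric $H$-solution on $[0,\delta_0]$ with initial datum $f_0$.
\end{theorem}

There are three difficulties in the proof.

$\bullet$ {\it Beyond the threshold no regularity is available.} We work from the dissipation alone. If $Z$ crosses $\Sigma$, the weight in \eqref{Diss} is not integrable over the directions $\om$. This forces $\nabla f$ to vanish on an unbounded region, which is impossible (Lemma \ref{rigid}).

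$\bullet$ {\it At the threshold the kernel is unbounded}, and the estimates of \cite{DW} degenerate. We arrange that the critical planes are tangent to a cylinder. Averaging over rotations then turns the singularity of $A$ into H\"older continuous coefficients, uniformly up to the threshold (Lemma \ref{coef}). The same symmetry gives back the $C^1$ control of $Z$ which this requires (Lemma \ref{radon}).

$\bullet$ {\it Diffusion tends to smooth out unstable structures.} We use a wave packet which has no effect on the critical planes and stabilizes their neighbours. The diffusion coefficient varies along the cylinder, so the packet decays unevenly, and what remains is destabilizing.

\subsubsection{Smooth solutions}
The second result describes what happens to the classical solution.

\begin{theorem}[Loss of stability in finite time]\label{T2}
Let $f_0$ be the datum of Theorem \ref{T1}. There is $T_*\in(0,\delta_0)$ such that the strong solution of {\rm(LB)} with datum $f_0$ is Schwartz and stable on $[0,T_*)$, and
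\[
\lim_{t\uparrow T_*}\ \inf_{k,v}|\varepsilon(k,k\cdot v)|=0 .
\]
The solution extends to a regular symmetric $H$-solution on $[0,T_*]$, continuous in $H^{7/4}_k$ for every $k$.
\end{theorem}

\begin{remark}
The size of $f$ remains bounded at $T_*$; it is the screening that becomes singular. Theorem \ref{T2} also shows that the $H^2$ smallness in the global theorem of \cite{DW} cannot be replaced by smallness of $\|f_0/\mu-1\|_{L^\infty}$.
\end{remark}

\begin{remark}
The Coulomb potential is not covered. Theorem \ref{T1} says nothing about continuations which break the symmetry or violate condition (i) of Definition \ref{Hsol}. Theorem \ref{T2} needs neither restriction, since strong solutions are unique.
\end{remark}

We close with the existence result on which Theorem \ref{T2} relies.

\begin{theorem}[{\cite[Theorem 3]{DW}}]\label{TDW}
Assume {\rm(A1)}, and let $n\ge3$ be an integer and $k>5$. Suppose that $0\le f_0\in H^{n+1}_k$ satisfies $\inf|\varepsilon|>0$ and has a positive lower bound on some ball. Then, for some $T>0$, {\rm(LB)} has a unique strong solution $0\le f\in L^\infty([0,T];H^n_k)$ with datum $f_0$.
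\end{theorem}

\subsection{Organization of the paper}
Section 2 constructs a marginally stable state. Section 3 studies the coefficients and the entropy dissipation near it. The two theorems are proved in Section 4. The Appendix contains two linear estimates.

\section{Preliminary lemmas on the dispersion function}

\subsection{The weight $A$}

\begin{lemma}\label{LA}
Let $z$ range over a bounded subset of ${\mathbb C}$.

{\rm(a)} $A(z)\ge c$ and $A(z)(\Im z)^2\le C$.

{\rm(b)} If $0<d\le1$ and $|z+s|\ge c(s-s_0+d)$ for all $s\ge s_0$, then $A(z)\le C(1+|\log d|)$ and $|\nabla A(z)|\le C/d$.

{\rm(c)} If $-\Re z$ stays in a compact subset of $(s_0,\infty)$, then $A(z)\ge c/|\Im z|$.
\end{lemma}

\begin{proof}
(a) The lower bound is clear. For large $r$ we have $|s(r)+z|\ge s(r)/2$ and use \eqref{V}. For the remaining $r$ we use $|\Im z|\le|s(r)+z|$.

(b) By \eqref{V}, $|z+s(r)|\ge c(r^2+d)$ for $r\le1$, and $|z+s(r)|\ge cs(r)$ for $r\ge1$. It remains to integrate $r^3(r^2+d)^{-2}$ and $r^3(r^2+d)^{-3}$ over $(0,1)$.

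(c) There is $r_z$, in a fixed compact subset of $(0,\infty)$, with $s(r_z)=-\Re z$. The function $s$ is uniformly Lipschitz near these points. Hence $|s(r)+z|\le2|\Im z|$ on an interval of length $c|\Im z|$ around $r_z$.
\end{proof}

\subsection{Cylindrical wave packets}
Fix $a>0$ and $\zeta\in C_c^\infty((\frac12,2))$ with $\zeta=1$ near $1$. For real $\psi\in C_c^\infty((0,\infty))$, real even $\chi\in C_c^\infty(\R)$ and small $\ell>0$, put
\[
q_\ell[\psi,\chi](v)=\zeta(\rho/a)\Psi_\ell(\rho)\chi(v_3),\qquad
\Psi_\ell(\rho)=\frac1\pi\int_0^\infty\psi(r)\cos\frac{ar}\ell\,J_0\Big(\frac{r\rho}\ell\Big)\dd r,
\]
where $J_0$ is the Bessel function. The {\it profile} of this packet is the Schwartz function
\[
W(\theta,\xi)=\int_0^\infty\psi(r)\widehat\chi(r\theta)e^{-{\rm i}r\xi}\dd r .
\]

\begin{lemma}\label{packet}
For every $j\ge0$,
\begin{equation}\label{pk1}
\big|\p_\rho^j\big(\zeta(\rho/a)\Psi_\ell\big)\big|\le C_j\,\ell^{1/2-j}\jb{(\rho-a)/\ell}^{-2}.
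\end{equation}
Moreover, for every $N$,
\begin{align}
\Delta_yq_\ell[\psi,\chi]&=\ell^{-2}q_\ell[-r^2\psi,\chi]+O(\ell^N),\label{pk2}\\
Z\big[q_\ell[\psi,\chi]\big](\vt,x)&=(1+\vt^2)\sum_\pm W\Big(\frac\vt\ell,\frac{x\mp a}\ell\Big)+O(\ell^N).\label{pk3}
\end{align}
The error in \eqref{pk2} is measured in the Schwartz space. The error in \eqref{pk3} is uniform, and its derivatives are $O(\ell^N)$ locally uniformly.
\end{lemma}

\begin{proof}
For $\rho\ge a/2$, write $J_0(s)=\sum_\pm e^{\pm{\rm i}s}j_\pm(s)$ with symbols $j_\pm$ of order $-1/2$. Integration by parts in $r$ gives $|\p_\rho^j\Psi_\ell|\le C\ell^{1/2-j}\jb{(\rho-a)/\ell}^{-N}$. For $\rho\le a/2$, write $J_0(s)=\frac1{2\pi}\int_0^{2\pi}e^{{\rm i}s\cos\phi}\dd\phi$. The phases $r(\pm a+\rho\cos\phi)/\ell$ are then non-stationary in $r$. This proves \eqref{pk1}, and shows that removing $\zeta$ changes $q_\ell$ by $O(\ell^N)$ in the Schwartz space.

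The Fourier transform of $y\mapsto\Psi_\ell(|y|)$ at a frequency of modulus $r$ is $2\ell r^{-1}\psi(\ell r)\cos(ar)$. This gives \eqref{pk2}. Inserting it in \eqref{Z} gives \eqref{pk3}.
\end{proof}

\subsection{A marginally stable state}

\begin{lemma}\label{base}
There are $a>0$ and a symmetric Schwartz function $f^\circ$ with $|f^\circ-\mu|\le\frac12\delta_0\mu$, such that $Z^\circ=Z[f^\circ]$ meets $\Sigma$ only at $(\vt,x)=(0,\pm a)$, and
\[
Z^\circ(0,a)=-s_0,\qquad \p_x\Im Z^\circ(0,a)>0 .
\]
\end{lemma}

\begin{proof}
The function $Z[\mu]$ is non-real for $u\neq0$, is positive for $u=0$, and tends to $0$ at infinity. So it stays at a positive distance from $\Sigma$.

Take $\psi,\chi\ge0$ of integral $1$. Their profile satisfies $W(0,0)=1$ and $|W|<1$ elsewhere. Also $W(\theta,0)$ is real, $\p_\xi\Im W(0,0)<0$ and $\p_\theta^2W(0,0)<0$. By the implicit function theorem, there is a rectangle $Q$ centred at the origin with the following property. If $Y(\theta,\xi)$ is even in $\theta$ and close enough to $-s_0W$ in $C^2(Q)$, then $\p_\xi\Im Y>0$ on $Q$, the zero set of $\Im Y$ in $Q$ is a graph $\xi=\xi(\theta)$, and
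\[
m(\theta)=s_0+\Re Y(\theta,\xi(\theta))
\]
is even and strictly convex.

Let $f^\circ=\mu-Mq_{\ell_0}[\psi,\chi]$, where the packet has radius $a_0$ and $|M-s_0|\le\epsilon$. We choose $\epsilon$ small, then $a_0$ so large that $z_0=Z[\mu](0,a_0)$ is small compared with $\epsilon$, and finally $\ell_0$ small. Put $\theta=\vt/\ell_0$ and $\xi=(x-a_0)/\ell_0$. By \eqref{pk3}, as $\ell_0\to0$,
\[
Z^\circ=Z[\mu]-MW+o(1)\ \hbox{ uniformly for }x\ge0,\qquad Z^\circ\to z_0-MW\ \hbox{ in }C^2_{\rm loc}(\R^2_{\theta,\xi}).
\]
Where $|W|$ is below a small fixed constant, $Z^\circ$ is close to $Z[\mu]$ and so avoids $\Sigma$. The other points outside $Q$ form a bounded set on which $\sup|W|<1$, so $|Z^\circ|<s_0$ there.

On $Q$ we apply the property above to $Y=Z^\circ$. We have $m(0)=s_0-M+O(|z_0|)+o(1)$, so $m(0)=0$ for some $M\in(s_0-\epsilon,s_0+\epsilon)$. For this $M$, $m(\theta)>0$ when $\theta\ne0$, and we take $a=a_0+\ell_0\xi(0)$. Finally, the packet has a fixed compact support and is $O(\ell_0^{1/2})$, which gives the bound on $f^\circ-\mu$.
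\end{proof}

We now fix a neighbourhood of $f^\circ$. Let
\[
\cN=\{|\vt|\le\delta_1,\ |x-a|\le\delta_2\},\qquad \|w\|_*=\|w\|_\cR+\|\nabla_{\vt,x}Z[w]\|_{L^\infty(\cN)},
\]
where $Z[w]$ is understood to be $C^1$ on $\cN$. Choose $\delta_2$, then $\delta_1$, then $\eta$ small. Every symmetric $f$ with $\|f-f^\circ\|_*\le\eta$ then has the following properties, with uniform constants.

\begin{enumerate}
\item[(N1)] On $\cN$, $\p_x\Im Z\ge c_0$ and $|\nabla_{\vt,x} Z|\le C_0$. The zero set of $\Im Z$ in $\cN$ is a $C^1$ graph $x=X(\vt)$, with $|X-a|\le\delta_2/2$ and $|X'|\le C_0/c_0$.
\item[(N2)] ${\rm dist}(Z,\Sigma)\ge c$ on all planes with $(\vt,|x|)\notin\cN$, including $\om=\pm e_3$.
\item[(N3)] $g\ge c$ for $|u|\le2a+1$, and $f\ge c$ on at least half of the unit ball. Also $f$ does not vanish a.e. on $U=\{\rho>2a,\ |v_3|<1\}$.
\end{enumerate}
The last two assertions follow from \eqref{Pl}. We may also require
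\begin{equation}\label{small}
\delta_2\le a/4,\qquad \delta_1(1+C_0/c_0)\le a/4 .
\end{equation}

Define the {\it stability margin}
\[
m[f](\vt)=s_0+\Re Z[f](\vt,X(\vt)),\qquad|\vt|\le\delta_1 .
\]
Then $f$ is stable if and only if $m[f]>0$. For $f^\circ$ we have $m^\circ\ge0$, $m^\circ(0)=0$ and, by evenness, $X^\circ(\vt)=a+O(\vt^2)$.

For $f=f^\circ+w$ we have $|X-X^\circ|\le C\|Z[w]\|_{L^\infty(\cN)}$. Let $\gamma(\vt)$ be the value of $\p_x\Re Z^\circ/\p_x\Im Z^\circ$ at $(\vt,X^\circ(\vt))$. A Taylor expansion of $Z^\circ$ gives
\begin{equation}\label{exp}
m[f^\circ+w](\vt)=m^\circ(\vt)+\big(\Re Z[w]-\gamma\Im Z[w]\big)(\vt,X^\circ(\vt))+O\big(\|w\|_*\|Z[w]\|_{L^\infty(\cN)}\big).
\end{equation}

\section{Crucial lemmas near the threshold}

In this section $f\ge0$ is symmetric and $\|f-f^\circ\|_*\le\eta$.

\subsection{The coefficients up to the threshold}

\begin{lemma}\label{coef}
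There is $\Lambda$ such that, if $m[f]\ge0$, then
\begin{equation}\label{H}
\begin{gathered}
\Lambda^{-1}\jb v^{-3}{\rm I}\le D\le\Lambda{\rm I},\qquad b\cdot D^{-1}b\le\Lambda,\\
\|(D,b)\|_{C^{2/5}(\R^3)}+\|\nabla(D,b)\|_{L^{13/4}(\R^3)}\le\Lambda .
\end{gathered}
\end{equation}
Among such $f$, $D[f]\to D[f^\circ]$ locally uniformly as $\|f-f^\circ\|_*\to0$. Also $D[f^\circ](v)\to0$ as $|v|\to\infty$.
\end{lemma}

\begin{proof}
{\bf Step 1. Pointwise bounds.} Let $d=\min\{1,\big||x|-X(\vt)\big|\}$ if $|\vt|\le\delta_1$, and $d=1$ otherwise. On $\cN$, for $s\ge s_0$,
\[
|\Im Z|\ge c_0|x-X|,\qquad \Re Z+s\ge s-s_0-C_0|x-X|.
\]
The second inequality uses $m[f]\ge0$. Together with (N2), these give $|Z+s|\ge c(s-s_0+d)$ on all planes.

Fix $\om$, and let $|u_1-u_2|\le1$, with corresponding values $d_1,d_2$ of $d$. The function $Z$ is $C^{1/2}$ in $u$, and is Lipschitz where $d$ is small. Suppose that $|u_1-u_2|\le cd_i$ for $i=1$ or $i=2$, with $c$ small. Then Lemma \ref{LA}(b) applies on the segment joining the two values of $Z$, and the two values of $A$ differ by at most $C(|u_1-u_2|/d_i)^{1/2}$. In the opposite case we use $A\le Cd^{-1/20}$ at both points.

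Let $S$ be $Ag$ or $Ag'$, and put $E=\jb u^{-8}d^{-9/20}$. We have shown that
\begin{equation}\label{S}
|S|\le CE,\qquad |S(\om,u_1)-S(\om,u_2)|\le C|u_1-u_2|^{2/5}\big(E(\om,u_1)+E(\om,u_2)\big).
\end{equation}

{\bf Step 2. Averaging over the planes through a point.} We claim that
\begin{equation}\label{sub}
\big|\{\om:\ d(\om,\om\cdot v)\le\sigma\}\big|\le C\sigma^{1/2}\qquad\forall\,v\in\R^3,\ \forall\,\sigma>0 .
\end{equation}
We may assume $\sigma<\min\{1,a/4\}$. Measuring $\phi$ from the direction of $y$, the planes through $v$ satisfy $x=\rho\cos\phi+\vt v_3$. If $\rho\ge a/4$, then for each $\vt$ the admissible $\phi$ have measure at most $C(\sigma/\rho)^{1/2}$.

If $\rho<a/4$, the set is empty unless $\delta_1|v_3|\ge a/4$. In that case $|v_3|\ge1+\sup|X'|$ by \eqref{small}. For each $\phi$ the admissible $\vt$ then have measure at most $C\sigma$. This proves \eqref{sub}.

By \eqref{sub}, $d^{-9/20}(\om,\om\cdot v)$ is bounded in $L^{16/15}(\dd\om)$, uniformly in $v$. In particular $R^*E\le C$, and \eqref{S} gives the $C^{2/5}$ bound. H\"older's inequality gives $R^*E(v)\to0$ as $|v|\to\infty$.

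As $\|f-f^\circ\|_*\to0$, the integrand of $D[f](v)$ converges for a.e. $\om$ and is uniformly integrable. So $D[f]\to D[f^\circ]$ pointwise. The $C^{2/5}$ bound makes the convergence locally uniform.

{\bf Step 3. The gradient.} Since $E$ is bounded in $L^2(\Sp^2\times\R)$, \eqref{S} gives $\|\Delta_jS\|_{L^2}\le C2^{-2j/5}$, where $\Delta_j$ acts in $u$. The dual of \eqref{Pl} is $\|\nabla R^*S\|_{L^2}\le C\|S\|_{L^2}$, and $\Delta_jR^*=R^*\Delta_j$. Hence
\[
\|\nabla\Delta_j(D,b)\|_{L^2}\le C2^{-2j/5},\qquad \|\nabla\Delta_j(D,b)\|_{L^\infty}\le C2^{3j/5}.
\]
By interpolation the $L^{13/4}$ norm is at most $C2^{-j/65}$, which is summable.

{\bf Step 4. Ellipticity.} Let $e\in\R^3$ have components $e_\parallel$ along $v$ and $e_\perp$ orthogonal to $v$. In polar coordinates about $v$,
\[
\int_{|\om\cdot v|\le1}(\om\cdot e)^2\dd\om\ \simeq\ \int_{\Sp^2}\jb{\om\cdot v}^{-8}(\om\cdot e)^2\dd\om\ \simeq\ \jb v^{-1}|e_\perp|^2+\jb v^{-3}|e_\parallel|^2 .
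\]
By (N3) and $A\ge c$, these quantities are at most $Ce\cdot De$. This is the lower bound on $D$.

Next, $|g'|\le C\jb u^{-8}$ and the Cauchy-Schwarz inequality give $(b\cdot e)^2\le C\int A\jb u^{-8}(\om\cdot e)^2\dd\om$, with $u=\om\cdot v$. For $|u|\le2a+1$ we have $\jb u^{-8}\le Cg$, and for other $u$ we have $A\le C$. Thus $(b\cdot e)^2\le Ce\cdot De$ for all $e$, which is the bound on $b\cdot D^{-1}b$.
\end{proof}

\subsection{Finite dissipation forbids crossing the threshold}

\begin{lemma}\label{rigid}
Suppose that $\sqrt{ff_*}$ has a weak projection gradient and $\cD(f)<\infty$. Then
\begin{equation}\label{fisher}
\int\jb v^{-5}|\nabla\sqrt f|^2\dd v\le C(1+\cD(f))
\end{equation}
and $m[f]\ge0$. Moreover the integral over $(\om,v,v_*)$ in Definition \ref{Hsol}{\rm(iii)} is absolutely bounded by $C_\varphi\cD(f)^{1/2}$, and equals $\int\nabla\varphi\cdot(D\nabla f-bf)\dd v$.
\end{lemma}

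\begin{proof}
{\bf Step 1. The full gradient.} Put $h=\sqrt f$. Recovering $\nabla h$ from projected gradients by integrating in $v_*$ is an idea of Desvillettes \cite{De}; we carry it out in weak form. Since $A\ge c$ and $\bG\perp v-v_*$,
\[
\iint|v-v_*|^{-1}|\bG|^2\dd v\dd v_*\le C\cD(f).
\]
Fix $0\le\zeta_0\in C_c^\infty(\R^3)$ equal to $1$ on the unit ball, and let ${\bf N}=|v-v_*|^2\Pi$, a polynomial matrix. Use the test fields $\Psi=|v-v_*|^2\zeta_0(v_*)\Xi(v)$. We obtain, in distributions,
\[
{\bf M}\nabla h=\int|v-v_*|^2\zeta_0(v_*)\bG\,\dd v_*-h\int h_*\nabla_{v_*}\cdot\big({\bf N}\zeta_0(v_*)\big)\dd v_*,\qquad {\bf M}(v)=\int{\bf N}\,h_*\zeta_0(v_*)\dd v_* .
\]
For a unit vector $e$, $e\cdot{\bf N}e$ is the squared distance from $v_*$ to the line $v+\R e$. So (N3) gives ${\bf M}\ge c{\rm I}$. Therefore
\[
|\nabla h|\le C\jb v^{5/2}\Big(\int|v-v_*|^{-1}|\bG|^2\dd v_*\Big)^{1/2}+C\jb v^2h,
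\]
which proves \eqref{fisher}. It follows that $\bG=\Pi(h_*\nabla h-h(\nabla h)_*)$. Since $\int\jb v^5f<\infty$, we also have $\nabla f\in L^1$, and so $R(h\,\om\cdot\nabla h)=g'/2$ a.e.

{\bf Step 2. Integration over planes.} The measure $|v-v_*|^{-1}\dd\om\,\dd v_*$ in \eqref{Diss} equals $\delta(\om\cdot(v-v_*))\dd v_*\dd\om$ with $\om\in\Sp^2$. For a.e. $(\om,v)$,
\begin{equation}\label{plane}
\int h_*\,\om\cdot\bG\;\delta(\om\cdot(v-v_*))\dd v_*=g\,\om\cdot\nabla h-\tfrac12hg' .
\end{equation}
By the Cauchy-Schwarz inequality, $\iint Ag^{-1}|g\,\om\cdot\nabla h-\frac12hg'|^2\dd\om\dd v\le\frac12\cD(f)$. On $\cN$ we have $g\ge c$, and $Ag'^2\le C$ by Lemma \ref{LA}(a). Hence
\begin{equation}\label{fin}
\int_{\{\om:\,(\vt,x)\in\cN\}}A\,(\om\cdot\nabla h(v))^2\dd\om<\infty\qquad\hbox{for a.e. }v .
\end{equation}

{\bf Step 3. No crossing.} Suppose that $m[f]<0$ on a closed interval $I$ of positive length. Lemma \ref{LA}(c) gives $A\ge c/|x-X(\vt)|$ for $\vt\in I$ and $x$ near $X(\vt)$.

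Let $v\in U$ satisfy \eqref{fin}, and let $(e_\rho,e_\phi,e_z)$ be the cylindrical components of $\nabla h(v)$. By \eqref{small}, $|X(\vt)-\vt v_3|<\rho$. So $x=\rho\cos\phi+\vt v_3$ equals $X(\vt)$ at two angles $\pm\phi_\vt$, with $\phi_\vt\in(0,\pi)$. Near them $A\ge c/|\phi\mp\phi_\vt|$, which is not integrable. Thus \eqref{fin} forces $\om\cdot\nabla h(v)=0$ at both angles, for a.e. $\vt\in I$. This means
\[
e_\phi=0,\qquad X(\vt)\,\frac{e_\rho}\rho+\vt\Big(e_z-\frac{v_3e_\rho}{\rho}\Big)=0 .
\]
By \eqref{small}, $|\vt X'|<X$, so $X(\vt)$ and $\vt$ are linearly independent functions on $I$. Hence $\nabla h=0$ a.e. on $U$. This set is connected and has infinite measure, so $f=0$ on $U$. That contradicts (N3).

{\bf Step 4. The weak form.} Now Lemma \ref{coef} applies. By the Cauchy-Schwarz inequality, the terms containing $\nabla\varphi$ and $(\nabla\varphi)_*$ are each absolutely bounded by
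\[
\cD(f)^{1/2}\Big(\int f|\nabla\varphi|^2\,{\rm Tr}\,D\,\dd v\Big)^{1/2}.
\]
They are equal, by exchange of $v$ and $v_*$. Formula \eqref{plane} shows that their sum is $\int\nabla\varphi\cdot(D\nabla f-bf)\dd v$.
\end{proof}

\section{Proof of Theorem \ref{T1} and Theorem \ref{T2}}

We use the quantity $[w]_t$, defined in \eqref{bracket}, and Lemmas \ref{radon} and \ref{linear} of the Appendix.

\begin{proof}[Proof of Theorem \ref{T1}]
{\bf Step 1. Choice of the datum.} Let $D_{\rho\rho}$ denote the radial diagonal entry of $D$, and let $\lambda(v_3)$ be the value of $D_{\rho\rho}[f^\circ]$ at $\rho=a$. By Lemma \ref{coef}, $\lambda$ is continuous, even, positive, and tends to $0$ at infinity.

Take nonzero $\psi\ge0$, and a nonzero even $\chi_0\in C_c^\infty(\R)$ with $\chi_0\ge0$ and $\widehat\chi_0\ge0$. Put
\[
\chi=\chi_0-\tfrac12\chi_0(\cdot-L)-\tfrac12\chi_0(\cdot+L),\qquad \widehat\chi(\theta)=(1-\cos L\theta)\widehat\chi_0(\theta).
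\]
Fix $L$ so large that $\int\lambda\chi>0$. The profile $W$ of $(\psi,\chi)$ satisfies
\begin{equation}\label{signs}
W(\theta,0)\ge0,\qquad W(0,0)=0,\qquad\hbox{while}\quad c_1:=\int r^2\psi\,\dd r\int\lambda\chi\,\dd v_3>0 .
\end{equation}

There are two small parameters: first $\tau\in(0,1)$ is fixed, and then $\ell\to0$. Constants $C$ depend on neither of them, and $o(\cdot)$ refers to $\ell\to0$ with $\tau$ fixed. Choose a smooth even $\tilde\lambda$ with $|\tilde\lambda-\lambda|\le\tau$ on ${\rm supp}\,\chi$. Set
\[
\alpha=\ell^{21/20},\qquad K=\ell^{-1/20},\qquad t_0=\tau\ell^2,\qquad \kappa=\frac{c_1\tau}{2s_0}.
\]
Using packets of radius $a$, define
\[
P_0=\alpha\,q_\ell[\psi,\chi],\qquad P_1=\alpha\ell^{-2}q_\ell[-r^2\psi,\tilde\lambda\chi],\qquad f_0=(1-\kappa\alpha)f^\circ+P_0 .
\]
For small $\ell$ we have $t_0\le\delta_0$ and $|f_0-\mu|\le\delta_0\mu$.

Let $P$ be $P_0$ or $\ell^2P_1$. It has a fixed compact support, and \eqref{pk1} gives
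\begin{equation}\label{Pn}
\|\p_\rho^jP\|_{L^p}\le CK\ell^{2-j},\qquad \|P\|_{W^{1,\infty}}=o(1).
\end{equation}
Derivatives in $v_3$ cost only a constant depending on $\tau$. Hence $[P]_{\ell^2}\le CK$ for small $\ell$, and Lemma \ref{radon} yields
\begin{equation}\label{Pz}
\|P\|_*\le C\ell^{1/20},\qquad \|Z[P]\|_{L^\infty(\cN)}\le C\alpha .
\end{equation}

{\bf Step 2. The datum is stable.} We have $X^\circ(\vt)-a=O(\vt^2)$, and $W$ is a Schwartz function. So \eqref{pk3} gives, uniformly for $|\vt|\le\delta_1$,
\[
Z[P_0](\vt,X^\circ(\vt))=\alpha\big(W(\vt/\ell,0)+O(\ell)\big).
\]
Also $Z^\circ(\vt,X^\circ(\vt))=m^\circ(\vt)-s_0$ is real. By \eqref{exp} and \eqref{Pz},
\begin{equation}\label{m0}
m[f_0](\vt)=(1-\kappa\alpha)m^\circ(\vt)+\alpha\big(\kappa s_0+W(\vt/\ell,0)+o(1)\big).
\end{equation}
This is positive for small $\ell$, by \eqref{signs}.

{\bf Step 3. Every solution stays near $f^\circ$.} Let $f$ be a regular symmetric $H$-solution on $[0,T]$ with datum $f_0$, where $T\le t_0$. Let $[0,T_1]$ be the largest subinterval on which $\|f(t)-f^\circ\|_*\le\eta$. By Definition \ref{Hsol}(i), this quantity is continuous in $t$, and it is $o(1)$ at $t=0$.

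On $[0,T_1]$, Lemma \ref{rigid} gives $m[f(t)]\ge0$ for a.e. $t$, hence for all $t$ by continuity. So \eqref{H} holds. Since $f$ is bounded, the same lemma shows that $f\in L^2_tH^1_{\rm loc}$ and that $f$ solves \eqref{FP} weakly. We regard $\cL$ as a given linear operator and put
\[
w=f-f_0-tP_1 .
\]
Then $w(0)=0$ and $\p_tw=\cL w+F$, where $F=\cL f_0-P_1+t\cL P_1$.

To estimate $F$, write $\cL=D:\nabla^2+(\nabla\cdot D-b)\cdot\nabla-\nabla\cdot b$. In each space $L^p_k$, it follows from \eqref{H}, \eqref{Pn} and \eqref{pk2} that
\begin{gather*}
\|\cL f^\circ\|\le C,\qquad \|\cL P_0-D_{\rho\rho}\p_\rho^2P_0\|=o(K),\\
\|P_1-\tilde\lambda\,\p_\rho^2P_0\|=o(K),\qquad \|t\cL P_1\|\le C\tau K+o(K).
\end{gather*}
Since $K\to\infty$, we get
\begin{equation}\label{F}
\|F(t)\|_{L^p_k}\le C_k\big\|(D_{\rho\rho}-\tilde\lambda)\p_\rho^2P_0\big\|_{L^p}+C_k\tau K+o(K).
\end{equation}
The right side is $O(K)$. Lemma \ref{linear} gives $[w(t)]_t\le CK$, and Lemma \ref{radon} gives $\|w(t)\|_*\le Ct^{1/20}K\le C\ell^{1/20}$. With \eqref{Pz} we conclude that
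\begin{equation}\label{close}
\|f(t)-f^\circ\|_*\le C\ell^{1/20}<\eta\qquad\hbox{on }[0,T_1].
\end{equation}
Therefore $T_1=T$. We record that on $[0,T]$
\begin{equation}\label{apriori}
m[f(t)]\ge0,\qquad \|f\|_{L^{40}_tW^{2,p}_k}+\|\p_tf\|_{L^{40}_tL^p_k}\le C_{k,\tau,\ell}\quad\forall\,k,
\end{equation}
with constants independent of $T$.

{\bf Step 4. The margin becomes negative.} Suppose that $T=t_0$. By \eqref{close} and Lemma \ref{coef}, on the support of $P_0$,
\[
|D_{\rho\rho}(t,v)-\tilde\lambda(v_3)|\le\tau+C|\rho-a|^{2/5}+o(1),
\]
uniformly in $t$ and in the solution. By \eqref{pk1}, the term $|\rho-a|^{2/5}$ contributes $O(\ell^{2/5}K)$ to \eqref{F}. So $\|F(t)\|_{L^p_k}\le C_k\tau K$ for small $\ell$. Lemmas \ref{linear} and \ref{radon} now give
\[
\|Z[w(t_0)]\|_{L^\infty(\cN)}\le Ct_0^{11/20}\,\tau K=C\tau^{31/20}\alpha .
\]
On the other hand, by \eqref{pk3},
\[
Z[t_0P_1](0,a)=-\tau\alpha\Big(\int r^2\psi\,\dd r\int\tilde\lambda\chi\,\dd v_3+o(1)\Big)=-\alpha\big(c_1\tau+O(\tau^2)+o(1)\big).
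\]
Apply \eqref{exp} at $\vt=0$ to $f(t_0)=f_0+t_0P_1+w(t_0)$. The contribution of $f_0$ is computed as in \eqref{m0}, with $m^\circ(0)=W(0,0)=0$. We find
\[
m[f(t_0)](0)\le\alpha\Big(-\frac{c_1\tau}2+C\tau^{31/20}+o(1)\Big).
\]
This is negative if $\tau$, and then $\ell$, are small enough. It contradicts \eqref{apriori}. Hence there is no regular symmetric $H$-solution on $[0,t_0]\subset[0,\delta_0]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Keep $f_0$ and $t_0$ as above.

{\bf Step 1. Strong solutions are $H$-solutions.} We use Theorem \ref{TDW} with $n=4$ and $k=20$. The solution is symmetric, by uniqueness. By interpolation it is continuous in $H^3_{15}$, so it satisfies Definition \ref{Hsol}(i) and remains stable for a short time. While it is stable, $A$ is bounded.

For $f\ge0$ one has $|\nabla f(v)|^2\le Cf(v)\|f\|_{C^2(B_1(v))}$. Thus $\nabla\sqrt f$ is bounded and square integrable, and (ii) and (iii) hold. Testing with $\log(f+\sigma)$ and letting $\sigma\to0$ gives the $H$-theorem $\frac{\dd}{\dd t}\int f\log f=-\cD(f)$.

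{\bf Step 2. Regularity away from the threshold.} Let $f$ be a regular symmetric $H$-solution on $[0,T]$, $T\le t_0$, with datum $f_0$ and $m[f(t)]\ge c>0$. We claim that $f(t)$ is bounded in the Schwartz space. By \eqref{apriori} and interpolation,
\begin{equation}\label{74}
f\in C_tH^{7/4}_k\cap L^2_tH^2_k\qquad\forall\,k .
\end{equation}
Assume inductively that $f\in L^\infty_tH^\sigma_k\cap L^2_tH^n_k$ for all $k$, where $n\ge2$ and $\sigma=\max\{n-1,7/4\}$.

By \eqref{Pl}, the functions $g$, $g'$ and $Z$ are bounded in $L^2_\om H^\sigma_u$. They are also bounded pointwise, and $Z$ stays in a compact set off $\Sigma$, where $A$ is smooth. The product and composition estimates in the variable $u$ bound $Ag$ and $Ag'$ in $L^2_\om H^\sigma_u$. Hence $\nabla(D,b)\in L^\infty_tH^\sigma$.

For $|\beta|=n$,
\[
\p_t\p^\beta f=\cL\p^\beta f+\nabla\cdot F_\beta,\qquad F_\beta=[\p^\beta,D]\nabla f-[\p^\beta,b]f .
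\]
Since $\sigma>3/2$ and $\sigma\ge n-1$, the Sobolev product rule gives $F_\beta\in L^2_tL^2_k$ for all $k$. The weighted $L^2$ energy estimate and \eqref{H} then give $f\in L^\infty_tH^n_k\cap L^2_tH^{n+1}_k$ for all $k$. This proves the claim.

{\bf Step 3. The maximal time.} Let $T_*$ be the supremum of the times $T\le t_0$ such that a stable Schwartz solution exists on $[0,T]$. Steps 1 and 2 give $T_*>0$. By \eqref{apriori}, the solution extends to $[0,T_*]$ and satisfies \eqref{74}.

The extension satisfies Definition \ref{Hsol}(i), by Step 3 of the previous proof and the last assertion of Lemma \ref{radon}. It satisfies (ii) by the $H$-theorem, since the weighted $L^2$ bounds keep the entropy bounded. It satisfies (iii) by Lemma \ref{rigid}. So it is a regular symmetric $H$-solution, and the previous proof shows that $T_*<t_0\le\delta_0$.

If $m[f(T_*)]>0$, then Step 2 shows that $f(T_*)$ is a stable Schwartz function. It is positive on some ball. Theorem \ref{TDW} and Steps 1 and 2 would continue the solution beyond $T_*$. Hence $m[f(T_*)](\vt)=0$ for some $\vt$; that is, $Z[f(T_*)]=-s_0$ on some plane. On this plane $1+\hV(0)Z[f(t)]\to0$ as $t\uparrow T_*$. Since $\hV$ is continuous at $0$, this gives $\inf|\varepsilon|\to0$.
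\end{proof}

\section{Appendix}

We prove here the two linear estimates used in Section 4. For axisymmetric $w$ and $0<t\le1$, let $[w]_t$ be the infimum of the numbers $K$ such that $\|w\|_{L^p_{10}}\le tK$ and, for each $t'\in(0,t]$, there is an axisymmetric decomposition
\begin{equation}\label{bracket}
w=w_1+w_2,\qquad \frac1{t'}\|w_1\|_{L^p_{10}}+\|w_2\|_{W^{2,p}_{10}}\le\Big(\frac t{t'}\Big)^{1/40}K .
\end{equation}
Clearly $[w]_t\le t^{-1}\|w\|_{L^p_{10}}+\|w\|_{W^{2,p}_{10}}$ and $[w]_1\le[w]_t$.

\subsection{Radon transforms of axisymmetric functions}

\begin{lemma}\label{radon}
Let $Q\subset\R^2_{\vt,x}$ be compact. Then
\[
\|w\|_\cR+\|\nabla_{\vt,x}Z[w]\|_{L^\infty(Q)}\le Ct^{1/20}[w]_t,\qquad \|Z[w]\|_{L^\infty(Q)}\le Ct^{11/20}[w]_t .
\]
Moreover, a family $w(t)$ which is continuous in $L^p_{10}$, with $[w(t)]_1$ bounded, has the continuity properties of Definition \ref{Hsol}{\rm(i)}.
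\end{lemma}

\begin{proof}
Put $\epsilon_j=t\,[w]_t\min\{1,(4^jt)^{-39/40}\}$. For $0<\beta<39/20$,
\begin{equation}\label{sum}
\sum_{j\ge0}2^{\beta j}\epsilon_j\le C_\beta\,t^{1-\beta/2}[w]_t .
\end{equation}

{\bf Step 1. All planes.} By H\"older's inequality on each plane, $w\mapsto\jb u^8Rw(\om,\cdot)$ maps $L^p_{10}$ to $L^p(\R)$ and $W^{2,p}_{10}$ to $W^{2,p}(\R)$, uniformly in $\om$. Use \eqref{bracket} with $t'=4^{-j}$ when $4^{-j}\le t$. Bernstein's inequality gives
\[
\|\Delta_j(\jb u^8Rw)\|_{L^\infty}\le C2^{2j/5}\epsilon_j .
\]
Then \eqref{sum} with $\beta=\frac32+\frac25=\frac{19}{10}$ bounds $\|w\|_\cR$.

{\bf Step 2. The gain from the symmetry.} Let
\[
\Gamma[w](\vt,x)=\int w\,\delta(y_1+\vt v_3-x)\dd v=\iint w(\sqrt s,v_3)\big(s-(x-\vt v_3)^2\big)_+^{-1/2}\dd s\,\dd v_3 .
\]
In the last integral $w$ is written as a function of $(\rho,v_3)$. By scaling,
\[
\big\|(s-s_1)_+^{-1/2}-(s-s_2)_+^{-1/2}\big\|_{L^{5/3}(\dd s)}=C|s_1-s_2|^{1/10}.
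\]
Therefore, for bounded $\vt,x_1,x_2$,
\[
|\Gamma[w](\vt,x_1)-\Gamma[w](\vt,x_2)|\le C|x_1-x_2|^{1/10}\int\jb{v_3}^{1/10}\|w(\cdot,v_3)\|_{L^p(\dd y)}\dd v_3\le C|x_1-x_2|^{1/10}\|w\|_{L^p_1}.
\]
We also have $\|\Gamma[w]\|_{L^1_x}\le\|w\|_{L^1}$ and $\p_x^2\Gamma[w]=\Gamma[\Delta_yw]$.

Let $\zeta_1(x)$ be a cutoff equal to $1$ on a neighbourhood of the projection of $Q$. We have shown that $w\mapsto\zeta_1\Gamma[w]$ maps $L^p_{10}$ to $C^{1/10}_x$ and $W^{2,p}_{10}$ to $C^{21/10}_x$. The same holds for $w\mapsto\zeta_1\Gamma[v_3w]$. By \eqref{bracket},
\begin{equation}\label{dy}
\|\Delta_j(\zeta_1\Gamma[w])\|_{L^\infty}+\|\Delta_j(\zeta_1\Gamma[v_3w])\|_{L^\infty}\le C2^{-j/10}\epsilon_j .
\end{equation}

{\bf Step 3. The dispersion function.} We have
\[
Z[w]=(1+\vt^2)\int\frac{\p_x\Gamma[w](\vt,x_*)}{x-x_*-{\rm i}0}\dd x_*,\qquad \p_\vt\Gamma[w]=-\p_x\Gamma[v_3w].
\]
On $Q$, the parts cut off by $1-\zeta_1$ contribute at most $C\|w\|_{L^1_1}\le Ct[w]_t$ to $Z[w]$ and to its gradient. For the other parts, the $j$-th dyadic block is multiplied by at most $C2^j$ in $Z[w]$, and by at most $C4^j$ in its gradient. Now use \eqref{dy}, and \eqref{sum} with $\beta=\frac9{10}$ and $\beta=\frac{19}{10}$.

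Finally, each dyadic block depends continuously on $w\in L^p_{10}$ and on $(\vt,x)$. The series converge geometrically, uniformly when $[w]_1$ is bounded. This proves the last assertion.
\end{proof}

\subsection{A weighted parabolic estimate}

\begin{lemma}\label{linear}
Let $T\le1$. Let $D(t,v)=D(t,v)^{\rm T}$ and $b(t,v)$ be measurable and satisfy \eqref{H} for each $t\in[0,T]$. Let $w\in C_tL^2\cap L^2_tH^1_{\rm loc}$ solve $\p_tw=\cL w+F$ with $w(0)=0$. For each $k\ge10$ there are $k'$ and $C$, depending only on $k$ and $\Lambda$, such that
\begin{equation}\label{MR}
\|\p_tw\|_{L^{40}_tL^p_k}+\|w\|_{L^{40}_tW^{2,p}_k}\le C\|F\|_{L^{40}_tL^p_{k'}} .
\end{equation}
If $w$ is axisymmetric, then $[w(t)]_t\le C\|F\|_{L^\infty_tL^p_{k'}}$ for $0<t\le T$.
\end{lemma}

\begin{proof}
{\bf Step 1. Reduction and energy estimate.} We have $(b\cdot e)^2\le\Lambda\,e\cdot De$ and $|b|\le\Lambda$. If $F=0$, testing with $w\zeta^2$ for a cutoff $\zeta$ gives
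\[
\frac{\dd}{\dd t}\int w^2\zeta^2\le C\int w^2(\zeta^2+|\nabla\zeta|^2).
\]
Letting $\zeta\to1$ proves uniqueness in the stated class.

Now mollify $D$ and $b$, and add a small multiple of ${\rm I}$ to $D$. This preserves \eqref{H} up to a constant, because $(b,D)\mapsto b\cdot D^{-1}b$ is convex. By weak compactness and uniqueness, it suffices to prove \eqref{MR} for these coefficients and for $F\in C_c^\infty$. Then $w$ is Schwartz in $v$. Testing with $\jb v^{np}|w|^{p-2}w$ gives, for every $n$,
\begin{equation}\label{Lp}
\sup_t\|w(t)\|_{L^p_n}\le C_n\|F\|_{L^1_tL^p_n}.
\end{equation}

{\bf Step 2. Coefficients depending only on time.} If ${\bf a}(t)\ge\nu{\rm I}$, $\p_tz-{\bf a}(t):\nabla^2z=F$ and $z(0)=0$, then
\begin{equation}\label{KP}
\|\nabla^2z\|_{L^{40}_tL^p}\le C\nu^{-1}\|F\|_{L^{40}_tL^p},
\end{equation}
with an absolute constant $C$. For ${\bf a}=\nu{\rm I}$ this is maximal regularity for the heat equation \cite{HP}. The general case follows by a device of Krylov and Priola \cite{KP}. Let $Y_t$ be a centred Gaussian process with independent increments and covariance $2\int_0^t({\bf a}-\nu{\rm I})$. Then $z(t,v)={\mathbb E}\,\tilde z(t,v+Y_t)$, where $\tilde z$ solves $(\p_t-\nu\Delta)\tilde z=F(t,v-Y_t)$ with $\tilde z(0)=0$. Minkowski's inequality gives \eqref{KP}.

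{\bf Step 3. Freezing the coefficients.} Take a partition of unity $(\zeta_i)$ subordinate to balls $B_i$ of bounded overlap, with centres $v_i$ and radii $r_i=c\jb{v_i}^{-15/2}$, and with $|\nabla^j\zeta_i|\le Cr_i^{-j}$. On $B_i$,
\[
|D(t,v)-D(t,v_i)|\le\Lambda c^{2/5}\jb{v_i}^{-3}.
\]
Apply \eqref{KP} to $\zeta_iw$, with ${\bf a}(t)=D(t,v_i)$ and $\nu=\Lambda^{-1}\jb{v_i}^{-3}$. For small $c$, the term $(D-{\bf a}):\nabla^2(\zeta_iw)$ is absorbed. This leaves
\[
\|\nabla^2(\zeta_iw)\|_{L^{40}_tL^p}\le C\jb{v_i}^{18}\|1_{B_i}\Phi\|_{L^{40}_tL^p},\qquad \Phi=|F|+(1+|\nabla D|+|\nabla b|)(|w|+|\nabla w|).
\]
The number of balls within distance $r$ of the origin is polynomial in $r$. Summing over $i$, and using the equation for $\p_tw$, we bound the left side of \eqref{MR} by $C\|\Phi\|_{L^{40}_tL^p_n}$ for some $n=n(k)$.

Since $\frac25=\frac4{13}+\frac6{65}$, H\"older's inequality gives
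\[
\|\Phi\|_{L^p_n}\le\|F\|_{L^p_n}+C\big\||w|+|\nabla w|\big\|_{L^p_n\cap L^{65/6}_n}.
\]
The exponent $65/6$ is smaller than the Sobolev exponent $3p/(3-p)=15$. Interpolating on unit cubes, we bound the last term by $\sigma\|w\|_{W^{2,p}_k}+C_\sigma\|w\|_{L^p_{k'}}$, for any $\sigma>0$ and some $k'=k'(k)$. With \eqref{Lp}, this proves \eqref{MR}.

{\bf Step 4. The decomposition.} Apply \eqref{MR} on $[0,t]$. Its right side is at most $Ct^{1/40}\|F\|_{L^\infty_tL^p_{k'}}$. Take $w_2=\frac1{t'}\int_{t-t'}^tw$ and $w_1=w(t)-w_2$. H\"older's inequality in time gives \eqref{bracket}, as well as the bound on $\|w(t)\|_{L^p_{10}}$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BCH} S. D. Baalrud, J. D. Callen, C. C. Hegna, A kinetic equation for unstable plasmas in a finite space-time domain, Phys. Plasmas 15 (2008).
\bibitem{Ba} R. Balescu, Irreversible processes in ionized gases, Phys. Fluids 3 (1960).
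\bibitem{CDR} A. Campa, T. Dauxois, S. Ruffo, Statistical mechanics and dynamics of solvable models with long-range interactions, Phys. Rep. 480 (2009).
\bibitem{CGMT} J. A. Carrillo, T. S. Gutleb, A. Medaglia, Y. Tang, A particle method for the space homogeneous Lenard-Balescu equation, arXiv:2611.30808.
\bibitem{De} L. Desvillettes, Entropy dissipation estimates for the Landau equation in the Coulomb case and applications, J. Funct. Anal. 269 (2015).
\bibitem{Du} M. Duerinckx, On the size of chaos via Glauber calculus in the classical mean-field dynamics, Comm. Math. Phys. 382 (2021).
\bibitem{DW} M. Duerinckx, R. Winter, Well-posedness of the Lenard-Balescu equation with smooth interactions, Arch. Ration. Mech. Anal. 247 (2023); arXiv:2111.13320.
\bibitem{ES} A. G. Emslie, D. F. Smith, Microwave signature of thick-target electron beams in solar flares, Astrophys. J. 279 (1984).
\bibitem{GS} N. Guillen, L. Silvestre, The Landau equation does not blow up, Acta Math. 234 (2025).
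\bibitem{HLP} L.-B. He, X. Lu, M. Pulvirenti, On semi-classical limit of spatially homogeneous quantum Boltzmann equation: weak convergence, Comm. Math. Phys. 386 (2021); arXiv:2010.01529.
\bibitem{HP} M. Hieber, J. Pr\"uss, Heat kernels and maximal $L^p$-$L^q$ estimates for parabolic evolution equations, Comm. Partial Differential Equations 22 (1997).
\bibitem{JN} J. Jung, T. T. Nguyen, Regular Lenard-Balescu equations in a periodic box, arXiv:2605.27802.
\bibitem{KP} N. V. Krylov, E. Priola, Poisson stochastic process and basic Schauder and Sobolev estimates in the theory of parabolic equations, Arch. Ration. Mech. Anal. 225 (2017).
\bibitem{LB} C. Le Bihan, Around the quantum Lenard-Balescu equation, arXiv:2501.06544.
\bibitem{Le} A. Lenard, On Bogoliubov's kinetic equation for a spatially homogeneous plasma, Ann. Phys. 10 (1960).
\bibitem{Pe} O. Penrose, Electrostatic instabilities of a uniform non-Maxwellian plasma, Phys. Fluids 3 (1960).
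\bibitem{St} R. M. Strain, On the linearized Balescu-Lenard equation, Comm. Partial Differential Equations 32 (2007).
\bibitem{Vi} C. Villani, On a new class of weak solutions to the spatially homogeneous Boltzmann and Landau equations, Arch. Ration. Mech. Anal. 143 (1998).
\end{thebibliography}

\end{document}
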